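\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Abb}{\mathbb A}
\newcommand{\Gbb}{\mathbb G}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\Rbb}{\mathbb R}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\In}{In}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}

\title[A Bernstein--Kouchnirenko theorem for Serre's multiplicity]
{A Bernstein--Kouchnirenko theorem for Serre's intersection multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
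We prove that Serre's intersection multiplicity of any number of convenient modules over a regular local ring is at least an intersection number of their tropicalizations. Equality holds exactly when the initial degenerations have no common point in the torus. There is no restriction on characteristic or ramification. The proof rests on a positivity theorem for excess intersections on toric modifications of the ring.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $(A,\fm,k)$ be a regular local ring of dimension $d$. Let $M_1,\dots,M_r$, $r\ge2$, be finite equidimensional $A$-modules whose supports meet only at $\fm$, and whose codimensions $c_l\ge1$ add up to $d$. Their \emph{intersection multiplicity} is
\[
\chi(M_1,\dots,M_r)=\sum_i(-1)^i\length H_i(M_1\otimes^L\cdots\otimes^LM_r).
\]
For $d$ hypersurfaces over a field, the local theorem of Kouchnirenko and Bernstein bounds this number below in terms of Newton polyhedra, and says when the bound is attained (\cite{Kou}, \cite{Bern}, \cite[Chapter IX]{Mon}). The problem considered here is to do the same for modules of any codimension, over any regular local ring.

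Over a field, bounds of this kind are obtained by moving the factors, for instance by the torus that rescales the coordinates. A ring such as $\Zbb_p[[x_1,\dots,x_d]]/(p-f)$ with $f\in(x)^2$ has no such action. For these \emph{ramified} rings, even Serre's conjecture that $\chi>0$ was proved only recently (\cite{OAI}, \cite{Ma}, \cite{Lau}). We solve the problem under Kouchnirenko's usual hypothesis of convenience.

\subsection{}\label{defs}
Fix a regular system of parameters $x_1,\dots,x_d$. A module $M$ of pure dimension $a$, $0<a<d$, is \emph{convenient} if
\[
\dim M/(x_i:i\in I)M\le\max(a-|I|,0)\qquad\text{for all }I\subseteq\{1,\dots,d\}.
\]
For $M=A/(f)$ this says that the Newton polyhedron of $f$ meets every axis.

A vector $w\in\Zbb^d_{>0}$ filters $A$ by the weights of monomials in $x$, and $\gr_wA=k[X_1,\dots,X_d]$. Let $\In_w(M)$ be the cycle of $\gr_w(M)\otimes\bar k$ on the torus $\Gbb_{m,\bar k}^d$. The vectors with $\In_w(M)\ne0$ are the positive integer points of a fan $\Trop(M)$ of dimension $a$ in the orthant. A maximal cone is weighted by the sum of the coefficients of $\In_w(M)$, for $w$ in its relative interior.

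If $M$ is convenient, there is exactly one way to give weights to the $a$-dimensional coordinate faces of the orthant so that, together with $\Trop(M)$, they form a balanced fan $\widehat{\Trop}(M)$ in $\Rbb^d$. Negative weights are allowed. These facts are verified in \S\ref{sec2}. We set
\[
\tau(M_1,\dots,M_r)=-\deg\big(\widehat{\Trop}(M_1)\cdots\widehat{\Trop}(M_r)\big).
\]
The product is the stable intersection: translate the fans generically and count their common points with weights and lattice indices (\cite{FS}).

\begin{example}
Let $d=2$ and $k=\bar k$. If $x_1,x_2$ have coprime orders $\alpha,\beta$ on a branch, its balanced fan consists of the rays through $(\alpha,\beta)$, $(1,0)$, $(0,1)$, with weights $1,-\alpha,-\beta$. Take a second branch with orders $\gamma,\delta$, and translate its fan by $(1,-1)$. The crossings give
\[
\tau=-\big(\alpha\delta-\alpha\delta-\alpha\delta+\max(\alpha\delta-\beta\gamma,0)\big)=\min(\alpha\delta,\beta\gamma).
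\]
\end{example}

\subsection{}
Our main result is the following.

\begin{theorem}\label{main}
Let $A$ be any regular local ring, and let $M_1,\dots,M_r$ be as above and convenient. Then
\[
\chi(M_1,\dots,M_r)\ \ge\ \tau(M_1,\dots,M_r).
\]
Equality holds if and only if, for every $w\in\Zbb_{>0}^d$, the supports of $\In_w(M_1),\dots,\In_w(M_r)$ have no common point.
\end{theorem}

The difference of the two sides is an intersection number on a modification of $\Spec A$. By a \emph{subdivision} we mean a smooth projective subdivision $\Sigma$ of $\Rbb^d_{\ge0}$ that refines the star subdivision at $(1,\dots,1)$. It gives a toric scheme $X_\Sigma\to\Abb^d_\Zbb$ and a regular scheme
\[
\pi:\cX=X_\Sigma\times_{\Abb^d_\Zbb}\Spec A\longrightarrow\Spec A .
\]
The closed fiber $E$ is a Cartier divisor. It is the union of the tori $O(\sigma)$ over $k$, where $\sigma$ runs over the \emph{interior} cones, that is, those meeting $\Rbb^d_{>0}$. A closed subscheme of $\cX$ of pure codimension $c$ is \emph{transverse} if it meets each of these tori in codimension at least $c$.

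\begin{theorem}\label{pos}
Let $Z_1,\dots,Z_r\subset\cX$, $r\ge2$, be transverse integral subschemes whose codimensions are positive and add up to $d$. Assume $\bigcap Z_l\subseteq E$ as sets. Then
\[
\chi(Z_1,\dots,Z_r):=\sum_i(-1)^i\length H^i(\cX,\cO_{Z_1}\otimes^L\cdots\otimes^L\cO_{Z_r})\ \ge\ 0,
\]
with equality if and only if $\bigcap Z_l=\emptyset$.
\end{theorem}

The intersection in Theorem~\ref{pos} may have any dimension. Convenience is needed only to pass from this statement to Theorem~\ref{main}; we do not give a tropical formula without it.

\subsection{}
Serre \cite{Ser} proved positivity of $\chi$ in equal and in unramified mixed characteristic. Roberts \cite{Rob} and Gillet--Soul\'e \cite{GS} proved his vanishing conjecture, and Gabber proved nonnegativity \cite{Bert}. Intersection numbers on the blow-up of $\fm$, which is the simplest $\cX$, were studied by Dutta \cite{Dut} and Skalit \cite{Ska}. On that blow-up, nonnegativity for unramified $A$ follows from work of Skalit, and strict positivity for finite intersections is proved in \cite{Ska} and \cite{OAI}. See \cite{CT} for several factors. Theorem~\ref{pos} covers excess intersections on all toric modifications. Its proof does not use the results of \cite{OAI}, \cite{Ma}, \cite{Lau}.

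Local tropicalizations were introduced by Popescu-Pampu and Stepanov \cite{PS}. Over a field, the relation between intersection numbers and stable intersections goes back to Fulton--Sturmfels \cite{FS}; see also Osserman--Payne \cite{OP}.

We follow Gabber in replacing a cycle by a regular alteration and passing to a normal cone, as does Lau \cite{Lau}. Gabber embeds the alteration in a projective bundle over the base. Over $\cX$ this is not enough, because the divisors in $E$ contribute negatively to the normal bundle. We embed it instead in a toric scheme that maps to $\cX$ by monomials. Its vertical divisors are varieties over $k$ with a large group action, which replaces the missing action on $A$. Embeddings transverse to toric strata were used over fields by Tevelev \cite{Tev} and Luxton--Qu \cite{LQ}.

\subsection{}
In \S\ref{sec2} we deduce Theorem~\ref{main} from Theorem~\ref{pos}, which is proved in \S\ref{sec3}. Examples are given in \S\ref{sec4}.

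There is a flat local map $A\to A'$ with $A'$ complete and $A'/\fm A'=\bar k$. It preserves lengths, pure codimension and initial cycles. So in \S\S\ref{sec2}--\ref{sec3} we assume that $k$ is algebraically closed. We use the intersection theory of \cite{Ful} over the regular base $\Spec A$, as in \cite[\S20.1]{Ful}, with dimensions normalized so that closed points over $\fm$ have dimension zero.

\section{Proof of Theorem~\ref{main}}\label{sec2}

\subsection{Two standard tools}\label{tools}
Let $X$ be regular and $W\subseteq X$ closed. Write $K^W(X)$ for the rational Grothendieck group of perfect complexes supported on $W$, and $F^\bullet$ for its filtration by codimension of support. By \cite[\S5]{GS}, $F^c$ is the sum of the Adams eigenspaces of weight at least $c$. Hence pull-back between regular schemes preserves $F^\bullet$, and
\[
F^cK^W\cdot F^{c'}K^{W'}\subseteq F^{c+c'}K^{W\cap W'}.
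\]
Since $F^{d+1}=0$ on $\Spec A$ and on $\cX$, the numbers $\chi$ above depend only on the cycles of the factors, and are multilinear in them. We may therefore take $M_l=\cO_{Y_l}$ with $Y_l$ integral.

Next let $t_1,\dots,t_s$ be part of a regular system of parameters of a regular local ring $R$, and let $X'\to\Abb^s_\Zbb$ be a toric modification. Then
\begin{equation}\label{torind}
\begin{gathered}
X'\text{ and }\Spec R\text{ are Tor-independent over }\Abb^s_\Zbb,\\
\text{and their fiber product is integral.}
\end{gathered}
\end{equation}
Indeed, the ring of a chart of $X'$ is an increasing union of fractional monomial ideals. For a monomial ideal $J$, the module $\Zbb[t]/J$ is filtered by modules $\Zbb[t]/(t_i:i\in I)$, and these have no higher Tor with $R$. So the same holds for $J$, and $J\otimes R\to R$ is injective. In particular $R\pi_*\cO_{\cX}=A$, and likewise for refinements. The scheme $\cX$ is regular, and the divisors $D_w$ given by the rays of $\Sigma$ have simple normal crossings (\cite{Kato}). We write $V(\sigma)=\bigcap_{w\in\sigma}D_w$, and call $\bigcup D_w$ the boundary.

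\subsection{Transverse subschemes}
If $Z$ is transverse of codimension $c$, then $Z\cap V(\sigma)$ has codimension at least $c$ in $V(\sigma)$ for \emph{every} cone $\sigma$. For a cone that is not interior, this holds because each component of $Z\cap V(\sigma)$ meets the Cartier divisor $E$, and $V(\sigma)\cap E$ is a union of tori of dimension less than $\dim V(\sigma)$.

\begin{claim}\label{refine}
Let $\rho:\cX'\to\cX$ come from a refinement, and let $Z$ be transverse of codimension $c$. Its strict transform $Z'$ is transverse and has support $\rho^{-1}(Z)$, and $L\rho^*[\cO_Z]\equiv[\cO_{Z'}]$ modulo $F^{c+1}$. The number in Theorem~\ref{pos} is unchanged by refinement.
\end{claim}

\begin{proof}
Each torus of the closed fiber of $\cX'$ maps onto a torus in $E$ by a homomorphism. So $\rho^{-1}(Z)$ meets it in codimension at least $c$. By the argument just given, the part of $\rho^{-1}(Z)$ in the boundary has codimension greater than $c$.

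On the other hand, every component of $\rho^{-1}(Z)$ has codimension at most $c$. This is Serre's inequality for heights in a regular ring \cite[V.B.6]{Ser}, applied to $\cX'$ and $\Pbb^n_Z$ in some $\Pbb^n_{\cX}$. Thus $\rho$ is an isomorphism at the generic points of $\rho^{-1}(Z)$. This gives the first assertions. The last follows from the projection formula.
\end{proof}

\begin{claim}\label{adapted}
Let $Y\subset\Spec A$ be integral of dimension $a$, and not contained in $\{x_1\cdots x_d=0\}$. Its strict transform $\widetilde Y$ is transverse for every sufficiently fine subdivision.
\end{claim}

\begin{proof}
A valuation of the function field of $Y$ centered at $\fm$ has rational rank at most $a$, by Abhyankar's inequality \cite{Abh}. So there are $d-a$ independent vectors $u\in\Zbb^d$ for which $x^u$ has value zero. For fixed vectors this is an open condition on the quasi-compact space of these valuations. Hence finitely many systems of vectors suffice.

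Choose $\Sigma$ so that each of these vectors is nonnegative or nonpositive on each cone. If $\widetilde Y$ meets $O(\sigma)$, take a valuation centered at a common point. It shows that $\sigma$ is orthogonal to one of the systems, so $\dim\sigma\le a$.

We conclude as in \cite{Hac}. Suppose that a component $B$ of $\widetilde Y\cap O(\sigma)$ has dimension greater than $a-\dim\sigma$, with $\dim\sigma$ maximal. Then $B$ is affine of positive dimension and $\overline B$ is complete. So $\overline B\smallsetminus B$ has dimension $\dim B-1$. It lies in tori belonging to larger cones, which contradicts maximality.
\end{proof}

The same argument shows that the maximal interior cones whose tori meet $\widetilde Y$ have dimension $a$. We now identify these cones with $\Trop(\cO_Y)$.

Let $w\in\Zbb^d_{>0}$ be primitive and lie in the relative interior of $\sigma$. Take a refinement having $w$ as a ray, with strict transform $\widetilde Y'$. The ring of the chart of this ray is the degree zero part of
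\[
A[t,\ x_1t^{-w_1},\dots,x_dt^{-w_d}]
\]
with the last $d$ generators inverted. Reducing modulo $t$ shows that $\In_w(\cO_Y)$ is the pull-back of $\widetilde Y'\cdot D_w$ along $\Gbb_m^d\to O(w)$. By Claim~\ref{refine},
\begin{equation}\label{initial}
|\In_w(\cO_Y)|\text{ is the preimage of }\widetilde Y\cap O(\sigma)\text{ under }\Gbb_m^d\to O(\sigma).
\end{equation}
Suppose $\dim\sigma=a$. The map $D_w\to\cX$ factors through $V(\sigma)$, so the same claim shows that $\In_w(\cO_Y)$ is the pull-back of the zero-cycle $\widetilde Y\cdot V(\sigma)$. The fibers of $\Gbb_m^d\to O(\sigma)$ are integral. Thus the weight of $\sigma$ is
\[
m(\sigma)=\chi(\widetilde Y,V(\sigma)).
\]

\subsection{The tropical term}
Let $Y$ be convenient, of dimension $a$ and codimension $c$, with $\widetilde Y$ transverse. An open boundary stratum of $\cX\smallsetminus E$ is flat over the coordinate stratum of $\Spec A$ below it. By convenience, $Y$ meets that coordinate stratum in codimension at least $c$. So every subvariety of $\pi^{-1}(Y)$ of codimension $c$ in $\cX$, other than $\widetilde Y$, lies in $E$. By \S\ref{tools},
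\begin{equation}\label{theta}
[\cO_{\widetilde Y}]\equiv L\pi^*[\cO_Y]+\theta\pmod{F^{c+1}K^{\pi^{-1}(Y)}(\cX)}
\end{equation}
for a rational $a$-cycle $\theta$ on $E$. The Chow groups of $E$ are generated by orbit closures, so we may take $\theta$ to be a combination of these.

The scheme $E$ is also the fiber over the origin of the toric variety $X_{\Sigma,k}$. Let $\overline X$ be a smooth toric completion of $X_{\Sigma,k}$. By \cite{FS}, the function $\sigma\mapsto\deg(\theta\cdot V(\sigma))$ on $a$-dimensional cones is a balanced fan, and products on $\overline X$ correspond to stable intersections.

Intersection numbers of $\theta$ with orbit closures are the same on $\overline X$ and on $\cX$. In both cases they are computed by applying the line bundles $\cO(D_w)|_E$ to $\theta$.

\begin{claim}\label{balanced}
The balanced fan of $\theta$ is $\widehat{\Trop}(\cO_Y)$.
\end{claim}

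\begin{proof}
If $\sigma\notin\Sigma$, then $V(\sigma)$ misses $E$ and the weight is zero. Let $\sigma\in\Sigma$, and suppose that the smallest coordinate face containing $\sigma$ has dimension greater than $a$. Then $\pi(V(\sigma))$ has codimension greater than $a$, and meets $Y$ only at $\fm$. By the projection formula and \S\ref{tools},
\[
\chi(L\pi^*\cO_Y,\cO_{V(\sigma)})=0.
\]
So \eqref{theta} shows that the weight of $\sigma$ is $\chi(\widetilde Y,V(\sigma))$. This is $m(\sigma)$ if $\sigma$ is interior. Otherwise it is zero, since then $\widetilde Y\cap V(\sigma)$ misses $E$ and is therefore empty.

It remains to check the uniqueness stated in \S\ref{defs}. A balanced fan supported on the $a$-dimensional coordinate faces has constant weight on each of them. The faces adjacent to a given $(a-1)$-dimensional face have independent directions, so all the weights vanish.
\end{proof}

\begin{prop}\label{formula}
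If all $\widetilde Y_l$ are transverse, then
\[
\chi(Y_1,\dots,Y_r)=\tau(Y_1,\dots,Y_r)+\chi(\widetilde Y_1,\dots,\widetilde Y_r).
\]
\end{prop}

\begin{proof}
Multiply the congruences \eqref{theta}; the product lies in $K^E(\cX)$. The class $L\pi^*[\cO_{Y_l}]$ is represented by a complex of free sheaves whose ranks have alternating sum zero. It therefore annihilates every class supported on $E$, and all mixed terms vanish. We get
\[
\chi(\widetilde Y_1,\dots,\widetilde Y_r)=\chi(Y_1,\dots,Y_r)+\deg(\theta_1\cdots\theta_r).
\]
The last term is $-\tau$ by Claim~\ref{balanced}.
\end{proof}

By \eqref{initial}, the $\widetilde Y_l$ have a common point exactly when the $\In_w(\cO_{Y_l})$ have one for some $w$. So Theorem~\ref{main} follows from Proposition~\ref{formula} and Theorem~\ref{pos}.

\section{Proof of Theorem~\ref{pos}}\label{sec3}

If $\bigcap Z_l$ is empty, then $\chi=0$. We assume that it is not empty and prove $\chi>0$. Put $a_l=\dim Z_l$.

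\subsection{Reduction to finite type}
Let $\Lambda$ be $k$ in equal characteristic, and the Witt ring of $k$ otherwise.

\begin{claim}
It suffices to treat rings $A$ essentially of finite type over $\Lambda$.
\end{claim}

\begin{proof}
We may assume that $A=\Lambda[[x]]/(f)$, with $f=0$ if $\Lambda=k$, and $f\equiv p$ modulo $(x)$ otherwise. By Popescu's theorem \cite{Pop}, $\Lambda[[x]]$ is a filtered colimit of smooth $\Lambda[x]$-algebras. Localize these and divide by $f$. This writes $A$ as a filtered colimit of regular local rings $S$, essentially of finite type over $\Lambda$ and with residue field $k$, in which $x_1,\dots,x_d$ is part of a regular system of parameters.

Choose finite locally free resolutions of the $\cO_{Z_l}$. For large $S$ they descend to complexes $\mathcal F_l$ on $X_\Sigma\times_{\Abb^d}\Spec S$ whose tensor product is exact outside $\{x=0\}$. Complete $x$ to a regular system of parameters $(x,y)$ of $S$, and put $A_0=S/(y)$. Let $\cX_0$ be the modification of $\Spec A_0$. Its closed fiber is again $E$.

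The complex $R\Gamma(\bigotimes\mathcal F_l)$ is supported on the regular local scheme $\Spec S/(x)$. Its class is therefore a multiple of the class of the Koszul complex on $x$. By \eqref{torind}, its formation commutes with the base changes to $A$ and to $A_0$. So $\bigotimes\mathcal F_l$ has the same Euler characteristic on $\cX$ and on $\cX_0$.

The restriction of $\mathcal F_l$ to the Cartier divisor $E$ resolves $\cO_{Z_l\cap E}$. By Nakayama's lemma and properness, $\mathcal F_l|_{\cX_0}$ resolves a sheaf $\mathcal G_l$ with no associated point in $E$. The support of $\mathcal G_l$ meets $E$ in $Z_l\cap E$, which has pure dimension $a_l-1$. So the components of this support have dimension at most $a_l$. Those of dimension $a_l$ are transverse and cover $Z_l\cap E$.

The supports of the $\mathcal G_l$ meet only in $E$. Thus $\chi(Z_1,\dots,Z_r)$ is a combination, with positive coefficients, of numbers of the same kind on $\cX_0$. At least one of them belongs to a nonempty intersection.
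\end{proof}

From now on $A$ is essentially of finite type over $\Lambda$. By Claim~\ref{refine} we may also assume that there is a closed point
\[
y\in Z_1\cap\dots\cap Z_r\cap O(w),\qquad\text{with }w\text{ an interior ray of }\Sigma.
\]

\subsection{A toric ambient space}\label{ambient}
Fix one of the $Z_l$ and call it $Z$. By de Jong \cite[Theorems 4.1 and 6.5]{dJ}, there is a projective, surjective, generically finite map $Z'\to Z$, with $Z'$ regular and integral, on which $\{x_1\cdots x_d=0\}$ is supported on a simple normal crossing divisor $\Delta_1\cup\dots\cup\Delta_s$. Write
\[
\dv(x_j)=\sum_i b_{ij}\Delta_i .
\]
Since $\fm\cO_{Z'}$ is invertible, the closed fiber of $Z'$ is the union of those $\Delta_i$ for which all $b_{ij}$ are positive. We call these components \emph{vertical}.

Choose a very ample line bundle $L_0$ on $Z'$ such that all $L_i=L_0(\Delta_i)$ are globally generated. Choose generating sections $\xi^{(i)}=(\xi^{(i)}_0,\dots,\xi^{(i)}_{m_i})$ of $L_i$, with $\xi^{(0)}$ embedding $Z'$ in $\Pbb_A^{m_0}$. Over $\Zbb$, define
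\[
H=\Big(\prod_{i=0}^s(\Abb^{m_i+1}\smallsetminus0)\times\Abb^s\times\Gbb_m^d\Big)\Big/\,\Gbb_m^{s+1}.
\]
The coordinates are $\xi^{(i)}$, $t_i$, $u_j$. In terms of the basic characters $\epsilon_0,\dots,\epsilon_s$ of $\Gbb_m^{s+1}$, their weights are
\[
\epsilon_i,\qquad \epsilon_i-\epsilon_0,\qquad -\sum_ib_{ij}(\epsilon_i-\epsilon_0).
\]
Then $H$ is a smooth toric scheme. Let $n$ be its relative dimension. By increasing $m_0$ we arrange that $n>d+\dim Z$.

The invariant monomials $u_j\prod_it_i^{b_{ij}}$ define a toric map $H\to\Abb^d$. On tori it is a split surjection, as one sees by rescaling the $u_j$. There is also a map $Z'\to H$. It is given by the sections $\xi^{(i)}$, the canonical sections $t_i$ of $\cO(\Delta_i)$, and the nowhere vanishing sections $u_j=x_j/\prod_it_i^{b_{ij}}$.

Remove from $H$ the loci $\{t_i=0,\ i\in J\}$ for which $\bigcap_{i\in J}\Delta_i=\emptyset$. If some $\Delta_i$ have a common point, then their vectors $(b_{ij})_j$ lie in a common cone of $\Sigma$, because $Z'$ maps to $\cX$. The rays of the coordinates $\xi$ map to zero. Hence $H\to\Abb^d$ lifts to $H\to X_\Sigma$. Put
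\[
P=H\times_{\Abb^d}\Spec A=H\times_{X_\Sigma}\cX .
\]
We have a closed embedding $Z'\subset P$ over $\cX$.

\begin{prop}\label{normal}
The scheme $P$ is regular of dimension $n$ along $Z'$. The normal bundle of $Z'$ in $P$ is globally generated on every vertical $\Delta_i$.
\end{prop}

\begin{proof}
The subscheme $P$ of $H\times\Spec A$ is cut out by the $d$ equations $x_j=u_j\prod t_i^{b_{ij}}$. So it has dimension at least $n$ at closed points over $\fm$. Let $\Delta_i$ be vertical. Modulo $t_i$ the equations become $x_j=0$, so
\[
P\cap\{t_i=0\}=H_i,\qquad H_i:=\{t_i=0\}\subset H_k.
\]
This is a smooth $k$-variety of dimension $n-1$. Hence $P$ is regular of dimension $n$ along it. Every closed point of $Z'$ lies on a vertical component, which proves the first assertion.

The restriction of the normal bundle to $\Delta_i=Z'\cap H_i$ is the normal bundle of $\Delta_i$ in $H_i$. The group $G=\prod_j\mathrm{GL}_{m_j+1}\times\Gbb_m^{s+d}$ acts on $H_i$. Its orbits are the strata determined by the vanishing of the $t_j$. The variety $\Delta_i$ is transverse to these strata in the differential sense, since $\bigcup\Delta_j$ has simple normal crossings and $k$ is perfect. So the vector fields coming from the Lie algebra of $G$ generate the normal bundle.
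\end{proof}

\subsection{The multiplicity as a Segre class}
Apply \S\ref{ambient} to each $Z_l$. We obtain $Z_l'\subset P_l$, the normal bundle $N_l$, and the toric scheme $H^l$ of relative dimension $n_l$.

We make the maps to $\cX$ flat, following Abramovich--Karu \cite[\S4]{AK}. Choose a refinement $\Sigma'$ such that the image of each cone of each $H^l$ is a union of cones of $\Sigma'$. Subdivide the fan of $H^l$ by the preimages of the cones of $\Sigma'$, and call the resulting toric scheme $\widehat H^l$. Each of its cones maps onto a cone of $\Sigma'$, so $\widehat H^l\to X_{\Sigma'}$ is equidimensional. Its source is Cohen--Macaulay and its target is regular, so it is flat. Put
\[
\widehat P_l=\widehat H^l\times_{X_{\Sigma'}}\cX',\qquad
V=\widehat P_1\times_{\cX'}\dots\times_{\cX'}\widehat P_r .
\]
The scheme $V$ is flat over $\cX'$ with integral generic fiber, so it is integral. Moreover
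\[
\dim V=d+\sum_l(n_l-d)=\sum_l(n_l-a_l)=\sum_l\operatorname{rank}N_l .
\]

Locally, $\widehat H^l\to H^l$ is pulled back from a toric modification in the coordinates $t_i$. Those $t_i$ that vanish at a closed point of $Z_l'$ are part of a regular system of parameters on both $Z'_l$ and $P_l$. By \eqref{torind}, the derived pull-back of $\cO_{Z_l'}$ to $\widehat P_l$ is the structure sheaf of an integral scheme $\widehat Z_l$, proper and birational over $Z_l'$.

Let $p_l:V\to P_l$ be the projections, and set
\[
W=\bigcap_lp_l^{-1}(Z_l'),\qquad N=\bigoplus_lp_l^*N_l|_W .
\]
The scheme $W$ is the fiber product of the $\widehat Z_l$ over $\cX'$. It is proper and supported over $\fm$, and
\begin{equation}\label{dimW}
\dim W\le\sum_la_l<\sum_l(n_l-d).
\end{equation}
By Proposition~\ref{normal}, $N$ is globally generated on each component of $W_{\mathrm{red}}$. For an integral closed subscheme $U\subseteq V$, the normal cone of $W\cap U$ in $U$ is a closed subcone of $N$. Define
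\[
\nu(U)=\int c(N)\cap s(W\cap U,U).
\]

\begin{claim}\label{segre}
$\nu(V)=\chi(Z_1,\dots,Z_r)\prod_l\deg(Z_l'/Z_l)$.
\end{claim}

\begin{proof}
The direct image of $\cO_{\widehat Z_l}$ on $\cX'$ is $\deg(Z_l'/Z_l)$ times the class of the strict transform of $Z_l$, up to classes of smaller dimension supported on it. By Claim~\ref{refine} and the K\"unneth formula for the flat maps $\widehat P_l\to\cX'$, the right-hand side is the Euler characteristic of $\bigotimes_l Lp_l^*\cO_{Z_l'}$ on $V$.

Now deform to the normal cone, as in Gabber's proof \cite[\S6.1]{Bert}. The deformation space of $W\subset V$ maps to that of $Z_l'\subset P_l$, in which $Z_l'\times\Abb^1$ is regularly embedded. Pull back the structure sheaves of these subschemes and tensor them. The result is a perfect complex supported on $W\times\Abb^1$. Its cohomology modules are finite over $A[t]$ and killed by a power of $\fm$. So its derived fibers at $t=1$ and $t=0$ have the same Euler characteristic.

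The fiber at $t=1$ is the complex above. The fiber at $t=0$ is the Koszul complex of the zero section of $N$, restricted to the cone $C_WV$. This cone has pure dimension equal to the rank of $N$. Filter its structure sheaf by powers of $\fm$ and apply Riemann--Roch over $k$. The Euler characteristic is then the degree of the intersection of $[C_WV]$ with the zero section. This is $\nu(V)$, by \cite[Example 4.1.8]{Ful}.
\end{proof}

\subsection{Positivity}
It remains to prove that $\nu(V)>0$. We first show that positivity passes from a divisor to the variety containing it. Identity \eqref{degree} below is an analogue of Rees's formula for degree functions \cite{Rees}.

\begin{claim}\label{step}
Let $U'\subset U\subseteq V$ be integral closed subschemes with $\dim U'=\dim U-1>\dim W$. Suppose that some $h\in A$ vanishes on $U'$ but not on $U$. If $\nu(U')>0$, then $\nu(U)>0$.
\end{claim}

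\begin{proof}
Let $B$ be the normalized blow-up of $U$ along $W\cap U$, with exceptional divisor $\Gamma=\sum e_j\Gamma_j$. Each $\Gamma_j$ is a complete $k$-variety, and $e_j>0$. On $\Gamma$, the line bundle $\cO(\Gamma)$ is a subbundle of $N$. Let $Q$ be the quotient, so that $c(Q)=c(N)/(1+\Gamma)$. Birational invariance of Segre classes \cite[Proposition 4.2]{Ful} gives
\[
\nu(U)=\sum_je_j\,q_j,\qquad q_j:=\int_{\Gamma_j}c(Q).
\]
Since $Q$ is globally generated on $\Gamma_j$, we have $q_j\ge0$. This argument shows that $\nu\ge0$ on all subvarieties of dimension greater than $\dim W$.

Write $\dv_U(h)=\sum\ell_iU_i$ and $\dv_B(h)=\sum f_j\Gamma_j+R$, where $R$ has no component in $\Gamma$. The cycle $R$ pushes forward to $\sum\ell_iU_i$. Also $\Gamma\cdot\dv_B(h)=0$ in the Chow group of $\Gamma$, so $\Gamma\cdot R=-\sum f_j\,\Gamma\cdot\Gamma_j$. Using birational invariance again,
\[
\sum_i\ell_i\,\nu(U_i)=\int\frac{c(N)}{1+\Gamma}\cap(\Gamma\cdot R)
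=\sum_jf_j\int_{\Gamma_j}\big(c(Q)-c(N)\big).
\]
The bundle $N$ comes from $W$ and $\dim\Gamma_j>\dim W$, so $\int_{\Gamma_j}c(N)=0$. Therefore
\begin{equation}\label{degree}
\sum_i\ell_i\,\nu(U_i)=\sum_jf_j\,q_j .
\end{equation}
The terms on the left are nonnegative, and the term of $U'$ is positive. So some $q_j$ is positive, and $\nu(U)>0$.
\end{proof}

The starting point of the induction lies in the fiber over $y$, where we can compute over the field $k$.

\begin{claim}\label{base}
Some component $V_0$ of the fiber of $V\to\cX'$ over $y$ has $\nu(V_0)>0$.
\end{claim}

\begin{proof}
Note that $\cX'\to\cX$ is an isomorphism near $y$. Fix $l$, and use the notation of \S\ref{ambient}. Let $C$ be a component of $Z\cap D_w$ through $y$. Some vertical component $\Delta_i$ maps onto $C$, and this map is generically finite. The vector $(b_{ij})_j$ is then a positive multiple of $w$, so $H_i$ maps to $D_w$.

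The torus of $H$ maps onto $O(w)$ by a split surjection. By equivariance, the part of $H_i$ over $O(w)$ is a product $O(w)\times F_l$, where $F_l$ is the fiber over $y$. Thus $F_l$ is smooth and irreducible of dimension $n_l-d$, with trivial normal bundle in $H_i$.

The scheme $W_l=Z'\cap F_l$ is the fiber of $\Delta_i\to C$ over $y$. It is embedded in the two smooth varieties $F_l$ and $\Delta_i$. By \cite[Example 4.2.6]{Ful},
\[
c(T_{F_l})\cap s(W_l,F_l)=c(T_{\Delta_i})\cap s(W_l,\Delta_i).
\]
On $W_l$ we have $c(T_{F_l})=c(T_{H_i})=c(N_l)\,c(T_{\Delta_i})$. Hence
\begin{equation}\label{factor}
\int c(N_l)\cap s(W_l,F_l)=\int s(W_l,\Delta_i)=\deg(\Delta_i/C)\cdot\operatorname{mult}_yC>0 .
\end{equation}

The strict transform of $H_i$ in $\widehat H^l_k$ is likewise a product $O(w)\times\widehat F_l$ over $O(w)$, and $\widehat F_l\to F_l$ is proper and birational. Put $V_0=\prod_l\widehat F_l$. It has dimension $\sum(n_l-d)$, so it is a component of the fiber. By birational invariance and the product formula \cite[Example 4.2.5]{Ful}, $\nu(V_0)$ is the product of the numbers \eqref{factor}.
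\end{proof}

Choose integral closed subschemes
\[
\{y\}=T_0\subset T_1\subset\dots\subset T_d=\cX',\qquad\dim T_j=j,\qquad T_1\not\subset D_w .
\]
Near $y$ the boundary is just $D_w$, so the image of $T_j$ in $\Spec A$ has dimension $j$. Hence some $h_j\in A$ vanishes on $T_{j-1}$ but not on $T_j$. Starting from $V_0$, let $V_j$ be a component of the preimage of $T_j$ that contains $V_{j-1}$. By flatness, $V_j$ dominates $T_j$ and has dimension $\dim V_0+j$. In particular $V_d=V$.

By \eqref{dimW}, Claim~\ref{step} applies to each pair $V_{j-1}\subset V_j$. So Claim~\ref{base} gives $\nu(V)>0$. By Claim~\ref{segre}, this proves Theorem~\ref{pos}. \qed

\section{Examples}\label{sec4}

\subsection{Hypersurfaces}\label{hyp}
Let $r=d$ and $M_l=A/(f_l)$, with $f_l$ convenient. The support function of the Newton polyhedron of $f_l$ is its weighted order $\operatorname{ord}_w(f_l)$. In \eqref{theta} we have $\theta_l=-G_l$, where
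\[
G_l=\sum_w\operatorname{ord}_w(f_l)\,D_w .
\]
So $\tau=-(-G_1)\cdots(-G_d)$. This is the mixed multiplicity of the associated monomial ideals, that is, the normalized mixed covolume of the Newton polyhedra \cite{KK}. Theorem~\ref{main} says that the length of $A/(f_1,\dots,f_d)$ is at least this covolume. Equality holds exactly when no system of initial forms has a solution in the torus, which is Bernstein's condition.

\subsection{General parameters}
Let $k$ be infinite, and choose $x$ so that the projectivized tangent cones of the $M_l$ meet all coordinate subspaces properly. Then the $M_l$ are convenient, and their strict transforms on the blow-up of $\fm$ are transverse. The cycle $\theta_l$ is $e(M_l)(-E)^{c_l}$, where $e$ denotes the Hilbert--Samuel multiplicity. So $\tau=\prod e(M_l)$, and equality holds exactly when the tangent cones meet only at the origin. This is the inequality discussed in \cite{Dut}, \cite{Ska}, \cite{CT}. When the tangent cones do meet, special parameters can give much more.

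\subsection{Two determinantal surfaces}
Let $A$ be any regular local ring of dimension $4$ with infinite residue field. Put
\[
\mathfrak a=(x_1^2,x_2^3,x_3^4,x_4^5),\qquad\mathfrak b=(x_1,x_2^2,x_3^3,x_4^4).
\]
Let $Y$ be defined by the maximal minors of a $2\times3$ matrix of general linear combinations of the generators of $\mathfrak a$. Define $Z$ in the same way from $\mathfrak b$.

Choose $\cX$ so that $\mathfrak a\cO_{\cX}=\cO(-G)$ and $\mathfrak b\cO_{\cX}=\cO(-G')$. The generators of $\mathfrak a$ give a map $\cX\to\Pbb^3_A$ that sends each torus of $E$ onto a torus orbit of $\Pbb^3_k$. A general twisted cubic meets these orbits properly. So $Y$ is convenient, and the preimage of the cubic is transverse and equals $\widetilde Y$. The weights of $Y$ are therefore three times those of the intersection of two general elements of $\mathfrak a$. The same holds for $Z$. Thus
\[
\tau(Y,Z)=-9\,G^2G'^2 .
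\]

As in \S\ref{hyp}, $-G^2G'^2$ is the colength of the ideal generated by two general elements of $\mathfrak a$ and two of $\mathfrak b$. For $w=(14,7,5,4)$ their initial forms generate $(X_3^4,X_4^5,X_1,X_2^2)$. So this colength is $40$.

On $\Trop(Y)$ the minimum of $(2w_1,3w_2,4w_3,5w_4)$ is attained at least three times. On $\Trop(Z)$ the same is true of $(w_1,2w_2,3w_3,4w_4)$. At a common point, two indices would attain both minima. This is impossible for positive $w$, because the ratios $2,\frac32,\frac43,\frac54$ are distinct. Hence $\widetilde Y\cap\widetilde Z=\emptyset$, the surfaces meet only at $\fm$, and
\[
\chi(Y,Z)=360 .
\]
The same computation with a general plane in place of one of the surfaces gives $e(Y)=18$ and $e(Z)=6$. The product of the multiplicities is only $108$.

\end{document}
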